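\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\II}{{\rm II}}

\begin{document}

\title[Minimal submanifolds of hyperbolic space]{Sharp isoperimetric and Sobolev inequalities on minimal submanifolds of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact $n$-dimensional minimal submanifold of the hyperbolic space $\Hy^{n+m}$, $m\le 4$, has at least as much boundary area as the geodesic ball of $\Hy^n$ with the same volume. Equality holds only for totally geodesic balls. Nothing is assumed about topology, stability or the number of boundary components. In particular, $L^2\ge 4\pi A+A^2$ on every compact minimal surface in $\Hy^3$, an inequality that Choe and Gulliver (1992) obtained for radially connected boundaries. The result is a special case of a sharp Michael--Simon inequality, which we prove by mass transport in the upper half-space model. As applications, we obtain sharp Poincar\'e--Sobolev and Rayleigh--Faber--Krahn inequalities on these minimal submanifolds.
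\end{abstract}
\maketitle

\section{Introduction}

A minimal submanifold of a space form is expected to satisfy the isoperimetric inequality of a totally geodesic one. In the Euclidean space this question goes back to Carleman \cite{Carleman}. Allard \cite{Allard} and Michael and Simon \cite{MS} obtained the inequality with a nonsharp constant. The sharp constant is due to Almgren \cite{Almgren} for area minimizers, and to Brendle \cite{Brendle} for arbitrary minimal submanifolds of codimension at most two. Brendle and Eichmair \cite{BE} gave a proof by optimal transport, and Tsiamis \cite{Tsiamis} treated varifolds of codimension two.

This paper concerns the hyperbolic space $\Hy^N$ of curvature $-1$. Let $n\ge 2$, and let $\omega_n$ be the volume of the open unit ball $B^n\subset\R^n$. A geodesic ball of radius $R$ in $\Hy^n$ has volume and boundary area
$$
{\sf V}(R)=n\omega_n\int_0^R\sinh^{n-1}r\dd r,\qquad {\sf A}(R)=n\omega_n\sinh^{n-1}R .
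$$
The \emph{isoperimetric profile} $I_n$ of $\Hy^n$ is given by $I_n({\sf V}(R))={\sf A}(R)$. The conjectured inequality for compact $n$-dimensional minimal submanifolds $\Sigma$ of $\Hy^N$ is
\begin{equation}\label{conj}
|\partial\Sigma|\ge I_n(|\Sigma|),
\end{equation}
where $|\Sigma|$ and $|\partial\Sigma|$ are the hyperbolic volumes. For a surface of area $A$ and boundary length $L$ it reads $L^2\ge 4\pi A+A^2$. We refer to Choe \cite{Choe} for a survey of this circle of problems.

Choe and Gulliver \cite{CG1} proved \eqref{conj} for surfaces with radially connected boundary, which include connected surfaces with at most two boundary components. Schulze \cite{Schulze} proved it for three-dimensional area minimizers. For general minimal submanifolds one has the linear inequality $|\partial\Sigma|\ge(n-1)|\Sigma|$, see Yau \cite{Yau} and Choe and Gulliver \cite{CG2}, and the nonsharp inequality of Hoffman and Spruck \cite{HS}. Sharp inequalities for modified notions of volume appear in \cite{CG2} and in Min and Seo \cite{MinSeo}.

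There has been much recent progress on the Cartan--Hadamard conjecture, by Chen, Ghomi and Wang \cite{CGW}, OpenAI \cite{OpenAI}, and Agnoletto, Da Silva, Nardulli and Resende \cite{ADNR}. Case and Mengesha \cite{CM} proved the sharp $L^2$-Michael--Simon inequality. However, a bound for domains or for least-volume fillings does not control the other minimal submanifolds spanning a given boundary. To our knowledge, \eqref{conj} has remained open even for surfaces in $\Hy^3$.

We prove \eqref{conj} in every dimension when the codimension is at most four. Submanifolds are smooth and immersed, and their boundary is smooth and possibly empty. We write $g$ for the hyperbolic metric, ${\rm d}v_g$ for the induced measure, and $H$ for the trace of the second fundamental form.

\begin{theorem}\label{main}
Let $\Sigma$ be a compact $n$-dimensional submanifold of $\Hy^{n+m}$, where $n\ge2$ and $m\le4$. Then
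\begin{equation}\label{main-ineq}
|\partial\Sigma|+\int_\Sigma|H|_g\dd v_g\ \ge\ I_n(|\Sigma|).
\end{equation}
Equality holds if and only if $\Sigma$ is a geodesic ball in a totally geodesic copy of $\Hy^n$. In particular, \eqref{conj} holds whenever $\Sigma$ is minimal.
\end{theorem}

Thus \eqref{main-ineq} is sharp for every value of the volume. The case $m\ge5$ is not settled here; see Remark \ref{rem-codim}.

We follow Balogh and Krist\'aly \cite{BK} in using mass transport, and our model case resembles their argument. In spaces with nonnegative Ricci curvature, they transport a set to a larger and larger ball, and the sharp isoperimetric constant appears in the limit. This cannot be repeated with growing geodesic balls of $\Hy^n$, since negative curvature works against the Jacobian estimate. In the upper half-space model, however, dilations are isometries. A hyperbolic ball of \emph{fixed} volume therefore becomes a large \emph{Euclidean} ball when it is sent to the point at infinity, and we may transport to it along straight lines. After rescaling, the target is the unit ball with density $h^{-n}$, where $h$ is an affine function. For a submanifold, the same function $h$ absorbs exactly the Euclidean mean curvature produced by the conformal factor.

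In positive codimension we determine the transport potential from a Neumann problem, as in the Aleksandrov--Bakelman--Pucci method of Cabr\'e \cite{Cabre} and Brendle \cite{Brendle}. The duality between the two viewpoints is discussed in \cite{BK}. The use of the normal bundle and the Jacobian formula are taken from \cite{Brendle}. To reach codimensions three and four, we prove a monotonicity lemma for the convex fibres of the transport map and differentiate twice in the squared radius of the target. One such differentiation is implicit in \cite{Brendle}, and was used by Bezdek and Connelly \cite{BC} for the Kneser--Poulsen problem.

By symmetrization, Theorem \ref{main} carries sharp functional inequalities from $\Hy^n$ to minimal submanifolds. For $1<p<n$, let $p^\star=np/(n-p)$, and let $S_{n,p}$ be the largest constant for which $\|\nabla f\|_{p}\ge S_{n,p}\|f\|_{p^\star}$ holds on $\R^n$, see Aubin \cite{Aubin} and Talenti \cite{Talenti}.

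\begin{theorem}\label{sobolev}
Let $\Sigma$ be as in Theorem \ref{main} and minimal. Assume that $(n,p)=(3,2)$, or that $n\ge4$ and $\frac{2n}{n-1}\le p<n$. Then every smooth function $f$ vanishing on $\partial\Sigma$ satisfies
\begin{equation}\label{sob-ineq}
\int_\Sigma|\nabla_gf|^p\dd v_g-\Big(\frac{n-1}{p}\Big)^p\int_\Sigma|f|^p\dd v_g\ \ge\ S_{n,p}^p\Big(\int_\Sigma|f|^{p^\star}\dd v_g\Big)^{p/p^\star}.
\end{equation}
The constant $S_{n,p}^p$ is optimal for each $\Sigma$.
\end{theorem}

Our last result concerns the first Dirichlet eigenvalue $\lambda_1$ of the Laplace--Beltrami operator.

\begin{theorem}\label{RFK}
Let $\Sigma$ be as in Theorem \ref{main} and minimal, and let $\Sigma^\star\subset\Hy^n$ be a geodesic ball of volume $|\Sigma|$. Then
$$\lambda_1(\Sigma)\ge\lambda_1(\Sigma^\star),$$
with equality if and only if $\Sigma$ is a geodesic ball in a totally geodesic copy of $\Hy^n$.
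\end{theorem}

Section \ref{sec-iso} contains the proof of Theorem \ref{main}. We describe the model case in \S\ref{sub-model}, prove the monotonicity lemma in \S\ref{sub-convex}, and treat the inequality and its equality case in \S\ref{sub-proof} and \S\ref{sub-rigid}. In Section \ref{sec-sob} we derive a P\'olya--Szeg\H o inequality and deduce Theorems \ref{sobolev} and \ref{RFK}.

\section{Sharp isoperimetric inequalities for submanifolds of $\Hy^{n+m}$}\label{sec-iso}

Fix a unit vector $e\in\R^n\subset\R^N$. We use the model
$$
\Hy^N=\{x\in\R^N:\ t:=\langle x,e\rangle>0\},\qquad g=t^{-2}\langle\cdot,\cdot\rangle .
$$
Norms, gradients, Hessians and Laplacians without the subscript $g$ refer to the Euclidean metric, or to the metric it induces on a submanifold. In dimension $n$ we have ${\rm d}v_g=t^{-n}{\rm d}x$. For a real parameter $\beta$, put
$$
h(\xi)=\beta+\langle\xi,e\rangle,\qquad \xi\in\R^N,
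$$
and for $\beta\ge1$ put
$$
J(\beta)=\int_{B^n}h(z)^{1-n}\dd z\in(0,\infty].
$$

\subsection{Transport to a large ball: the model case}\label{sub-model}

Since $I_n'({\sf V}(R))=(n-1)\coth R$, the profile $I_n$ is strictly concave. As $I_n(0)=0$, it is also strictly subadditive. Its tangent lines can be expressed through $J$.

\begin{lemma}\label{lem-profile}
For every $V>0$ and $\beta\ge1$,
$$(n-1)\beta V+J(\beta)\ge I_n(V).$$
Equality holds if and only if $\beta=\coth R$, where ${\sf V}(R)=V$.
\end{lemma}

\begin{proof}
Let first $\beta=\coth R$ for some $R>0$. The Euclidean ball $\beta e+B^n$ is a geodesic ball of $\Hy^n$ with diameter $\log\frac{\beta+1}{\beta-1}=2R$. Hence ${\sf V}(R)=\int_{B^n}h^{-n}\dd z$ and
$$
{\sf A}(R)=\int_{B^n}{\rm div}(h^{1-n}z)\dd z=\int_{B^n}\big(h^{1-n}+(n-1)\beta h^{-n}\big)\dd z=J(\beta)+(n-1)\beta{\sf V}(R).
$$
So $V\mapsto(n-1)\beta V+J(\beta)$ is the tangent line of $I_n$ at ${\sf V}(R)$, and the claim follows from strict concavity.

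For fixed $V$, the value of this tangent line is strictly increasing in $R$ once ${\sf V}(R)>V$. By monotone convergence it tends to $(n-1)V+J(1)$ as $R\to\infty$. This gives strict inequality for $\beta=1$.
\end{proof}

The following argument for a smooth bounded domain $\Omega\subset\Hy^n$ is not needed later, but it illustrates the choices made in \S\ref{sub-proof}. Let $|\Omega|={\sf V}(R)$ and $\beta=\coth R$. The Euclidean balls $K_k=k(\beta e+B^n)$ become large as $k\to\infty$, and all have hyperbolic volume $|\Omega|$. The Brenier map from ${\rm d}v_g|_\Omega$ to ${\rm d}v_g|_{K_k}$ is $k(\beta e+\nabla u)$, where $u$ is convex and independent of $k$, and $\nabla u$ pushes ${\rm d}v_g|_\Omega$ to $h^{-n}{\rm d}z|_{B^n}$; see \cite{Villani}. The Monge--Amp\`ere equation reads $\det(t\nabla^2u)=h(\nabla u)^n$, so that $t\Delta u\ge nh(\nabla u)$ almost everywhere. Since $|\nabla u|\le1$ and the singular part of $\Delta u$ is nonnegative, the divergence theorem for $t^{1-n}\nabla u$ gives
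\begin{align*}
|\partial\Omega|&\ge\int_\Omega\big(t\Delta u-(n-1)\langle\nabla u,e\rangle\big)\dd v_g\\
&\ge\int_\Omega\big((n-1)\beta+h(\nabla u)\big)\dd v_g=(n-1)\beta|\Omega|+J(\beta)=I_n(|\Omega|).
\end{align*}
This is the classical isoperimetric inequality in $\Hy^n$.

\subsection{A monotonicity lemma for convex sets}\label{sub-convex}

In this subsection $B_r$ and $S_r$ denote the open ball and the sphere of radius $r$ about the origin of $\R^4$.

\begin{lemma}\label{lem-convex}
Let $C\subset\R^4$ be closed and convex, and let $\eta$ be an affine function that is positive on $B_\rho$. Then
$$
q(r)=r^{-3/2}\int_{S_r\setminus C}\eta\dd\mathcal H^3
$$
is nondecreasing on $(0,\rho)$.
\end{lemma}

\begin{proof}
The set $C$ is the intersection of a decreasing sequence of polyhedra. By monotone convergence we may assume that $C$ is a polyhedron. Then $\partial C$ meets every sphere in a null set, so $q$ is continuous. It therefore suffices to show, for each $r\in(0,\rho)$, that
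\begin{equation}\label{dini}
\liminf_{s\downarrow r}\frac{q(s)-q(r)}{s-r}\ge0 .
\end{equation}
If $C\cap\overline B_r=\emptyset$, then $q(s)=2\pi^2\eta(0)s^{3/2}$ for $s$ near $r$, and \eqref{dini} holds. Otherwise, let $z$ be a point at which $\eta$ attains its minimum over $C\cap\overline B_r$.

We use polar coordinates about $z$. For $\theta\in S_1$ and $r\le s<\rho$, put
$$
a=\langle z,\theta\rangle,\qquad p_s=\sqrt{a^2+s^2-|z|^2},\qquad \ell_s=p_s-a,\qquad y_s=z+\ell_s\theta .
$$
Thus $y_s$ is the point where the ray from $z$ in the direction $\theta$ leaves $\overline B_s$. Since $\langle y_s,\theta\rangle=p_s$, the area element of $S_s$ is $s\ell_s^3p_s^{-1}{\rm d}\theta$. Consequently
\begin{equation}\label{polar}
q(s)=\int_{S_1}{\bf 1}_{\{y_s\notin C\}}\,\eta(y_s)\,w_s\dd\theta,\qquad w_s=\frac{\ell_s^3}{p_s\sqrt s}.
\end{equation}
This also holds when $s=r=|z|$, in which case the directions with $a\ge0$ have $\ell_r=0$ and contribute nothing.

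For $s>r$ we have $0<\ell_s\le2p_s$ and $p_s\le s$, and hence
$$
\partial_s\log w_s=\frac{s}{p_s}\Big(\frac3{\ell_s}-\frac1{p_s}\Big)-\frac1{2s}\ge\frac{s}{2p_s^2}-\frac1{2s}\ge0 .
$$
The indicator in \eqref{polar} is nondecreasing in $s$ as well, because $C$ is convex and contains $z$. Let
$$E=\{\theta:\langle\nabla\eta,\theta\rangle<0\},\qquad E_0=\{\theta:\ell_r=0\}.$$
For $\theta\notin E$, all three factors in \eqref{polar} are nonnegative and nondecreasing in $s$. For $\theta\in E\setminus E_0$ we have $\eta(y_r)<\eta(z)$. By the choice of $z$ this forces $y_r\notin C$, and then $y_s\notin C$ for all $s\ge r$. It follows that
\begin{equation}\label{split}
q(s)-q(r)\ge q_0(s)-q_0(r)-\int_{E_0}\eta(y_s)w_s\dd\theta,
\end{equation}
where
$$
q_0(s)=\int_E\eta(y_s)w_s\dd\theta=s^{-3/2}\int_{S_s\cap\{\eta<\eta(z)\}}\eta\dd\mathcal H^3 .
$$

If $\eta$ is constant, then $q_0=0$. Otherwise, after a rotation, $\eta$ is an increasing function of the first coordinate $\tau$ alone, and slicing gives
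$$
q_0(s)=4\pi\int_{-s}^{z_1}\eta(\tau)\sqrt{s-\tau^2/s}\,\dd\tau .
$$
In both cases $q_0$ is nondecreasing.

It remains to estimate the last term of \eqref{split}. If $|z|<r$, then $E_0$ is empty. If $|z|=r$, then $E_0=\{a\ge0\}$. With $\varepsilon=s^2-r^2$ we have $\ell_s=\varepsilon/(p_s+a)\le\varepsilon/p_s$ on $E_0$, so that
$$
\frac{w_s}{\varepsilon}\le\frac1{\sqrt r}\,\frac{\varepsilon^2}{(a^2+\varepsilon)^2}.
$$
By dominated convergence, the last term of \eqref{split} is $o(\varepsilon)$. This proves \eqref{dini}.
\end{proof}

\subsection{Proof of the sharp isoperimetric inequality}\label{sub-proof}

Since $\Hy^{n+m}$ is totally geodesic in $\Hy^{n+4}$, we may assume that $m=4$. Put $N=n+4$. By the subadditivity of $I_n$, we may also assume that $\Sigma$ is connected. We write
$$
P=|\partial\Sigma|+\int_\Sigma|H|_g\dd v_g ,
$$
and use the same letter for a point of $\Sigma$ and for its position in $\R^N$.

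Let $\II_0$ and $H_0$ be the Euclidean second fundamental form of $\Sigma$ and its trace. Let $\nu$ be the Euclidean outward unit conormal along $\partial\Sigma$. The hyperbolic second fundamental form is
\begin{equation}\label{conformal}
\II(X,Y)=\II_0(X,Y)+t^{-1}\langle X,Y\rangle\,e^\perp .
\end{equation}
Thus the normal field $b=tH_0+ne^\perp$ satisfies $|b|=|H|_g$.

\medskip
{\bf Step 1:} {\it the potential.} Let $\chi(a)=\max\{-1,\min\{1,a\}\}$. We claim that there are $\beta\in\R$ and $u\in\mathcal C^2(\Sigma)$ such that
\begin{equation}\label{pde}
\begin{cases}
t\Delta u-(n-1)\langle\nabla u,e\rangle=n\beta+\chi(\langle\nabla u,e\rangle)-|b|&\text{in }\Sigma,\\
\langle\nabla u,\nu\rangle=1&\text{on }\partial\Sigma .
\end{cases}
\end{equation}
The left-hand side of the equation equals $t^n\,{\rm div}(t^{1-n}\nabla u)$. Given $w\in\mathcal C^1(\Sigma)$, define $\beta_w$ by
$$
P=n\beta_w|\Sigma|+\int_\Sigma\chi(\langle\nabla w,e\rangle)\dd v_g .
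$$
This is the compatibility condition for the linear Neumann problem obtained from \eqref{pde} by using $n\beta_w+\chi(\langle\nabla w,e\rangle)-|b|$ as the right-hand side. Let $u_w$ be its solution with mean zero.

These right-hand sides are uniformly bounded, and depend continuously on $w$ in the sup norm. By the $W^{2,p}$-estimate with $p>n$, the map $w\mapsto u_w$ is continuous on $\mathcal C^1(\Sigma)$ and has relatively compact range. Schauder's fixed point theorem gives a solution $u\in W^{2,p}(\Sigma)$ of \eqref{pde}. The right-hand side is then H\"older continuous, so $u\in\mathcal C^{2,\alpha}(\Sigma)$ for some $\alpha>0$. This proves the claim.

From now on, $h$ is defined with this value of $\beta$. We record that
\begin{equation}\label{P}
P=(n-1)\beta|\Sigma|+\int_\Sigma\big(\beta+\chi(\langle\nabla u,e\rangle)\big)\dd v_g .
\end{equation}

\medskip
{\bf Step 2:} {\it the transport map and its Jacobian.} For an interior point $x$ and $y\in T_x^\perp\Sigma$, set
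$$
\Phi(x,y)=\nabla u(x)+y,\qquad M(x,y)=\nabla^2u(x)-\langle\II_0(x),y\rangle .
$$
The map $\Phi$ is of class $\mathcal C^1$ on the normal bundle. Its differential is block triangular, with diagonal blocks $M$ and the identity, so its Jacobian is $\det M$. Let
$$\mathcal U=\{(x,y):\ x\in\Sigma\setminus\partial\Sigma,\ y\in T_x^\perp\Sigma,\ |\nabla u(x)|^2+|y|^2<1\}.$$
On $\mathcal U$ the truncation in \eqref{pde} is inactive, so $t\Delta u=nh(\nabla u)-|b|$. Since $tH_0=b-ne^\perp$, we obtain
\begin{equation}\label{trace}
{\rm tr}\,(tM)=nh(\Phi)-|b|-\langle b,y\rangle\le nh(\Phi)\qquad\text{on }\mathcal U .
\end{equation}

Let $C_x$ be the set of those $y\in T_x^\perp\Sigma$ for which $x$ is a global minimum point of $u-\langle\Phi(x,y),\cdot\rangle$ on $\Sigma$. It is defined by affine inequalities in $y$, so it is closed and convex. Moreover, $M(x,y)\ge0$ for $y\in C_x$.

Let $\xi\in B^N$. The function $u-\langle\xi,\cdot\rangle$ has outward derivative $1-\langle\xi,\nu\rangle>0$ along $\partial\Sigma$. Hence each of its minimum points $x$ is interior, and $\xi=\Phi(x,y)$ for some $y\in C_x$. By \eqref{trace}, $h(\xi)\ge0$. Since $\xi$ was arbitrary,
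\begin{equation}\label{beta}
\beta\ge1,\qquad\text{and so } h>0\text{ on }B^N .
\end{equation}

The position of every such minimum point is a subgradient at $\xi$ of the convex function
$$v(\xi)=\max_{x\in\Sigma}\big(\langle\xi,x\rangle-u(x)\big).$$
This position is therefore unique for almost every $\xi$. The map $\nabla v$ is the optimal transport map from $B^N$ into $\Sigma$ associated with $u$.

If $\Sigma$ is not embedded, finitely many points may share both their position and their value of $u$. Such points are minimum points for the same vectors $\xi$. We keep one point in each such class and reset $C_x=\emptyset$ for the others. For a Borel choice, cover $\Sigma$ by a finite list of open sets on which the immersion is injective, and keep the point that lies in the earliest set.

Now almost every $\xi\in B^N$ has exactly one preimage $(x,y)$ under $\Phi$ with $y\in C_x$. On $\mathcal U$ define
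$$
G(x,y)={\bf 1}_{C_x}(y)\,\frac{\det(tM(x,y))}{h(\Phi(x,y))^n}.
$$
By \eqref{trace} and the arithmetic--geometric mean inequality, $0\le G\le1$. Since ${\rm d}v_g=t^{-n}{\rm d}x$, the area formula gives, for $0<\sigma<1$, the identity
\begin{equation}\label{area}
\int_{\{|\xi|^2<\sigma\}}h(\xi)^{1-n}\dd\xi=\int_\Sigma\int_{\{|y|^2<\sigma-|\nabla u|^2\}}h(\Phi)\,G\dd y\dd v_g .
\end{equation}

\medskip
{\bf Step 3:} {\it differentiation in the squared radius.} Fix an interior point $x$ with $|\nabla u(x)|<1$, and let $\rho=(1-|\nabla u(x)|^2)^{1/2}$. Both $M$ and $h(\Phi)$ are affine in $y$, and $\det^{1/n}$ is concave on nonnegative symmetric matrices. Hence, for $0<\lambda\le1$, the set
$$
\{y\in B_\rho:\ G\ge\lambda\}=\{y\in B_\rho\cap C_x:\ \det(tM)^{1/n}\ge\lambda^{1/n}h(\Phi)\}
$$
is convex and relatively closed in $B_\rho\subset T_x^\perp\Sigma\cong\R^4$. We apply Lemma \ref{lem-convex} to its closure, with $\eta=h(\Phi(x,\cdot))$, and integrate over $\lambda\in(0,1)$. This shows that
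\begin{equation}\label{qx}
q_x(r):=r^{-3/2}\int_{\{|y|=r\}}h(\Phi)(1-G)\dd\mathcal H^3
\end{equation}
is nonnegative and nondecreasing on $(0,\rho)$.

The ball $\{|y|^2<\tau\}$ of $\R^4$ has volume $\pi^2\tau^2/2$. Writing $\R^N=\R^n\times\R^4$ and recalling that $e\in\R^n$, we see that the left-hand side of \eqref{area} equals
$$
\frac{\pi^2}2\int_{B^n}h(z)^{1-n}(\sigma-|z|^2)_+^2\dd z .
$$
Since $h$ is affine, the average of $h(\Phi(x,\cdot))$ over a centred ball of $T_x^\perp\Sigma$ is $h(\nabla u(x))$. Thus \eqref{area} is equivalent to
\begin{multline}\label{defect}
\frac{\pi^2}2\Big(\int_\Sigma h(\nabla u)(\sigma-|\nabla u|^2)_+^2\dd v_g-\int_{B^n}h^{1-n}(\sigma-|z|^2)_+^2\dd z\Big)\\
=\int_\Sigma\int_{\{|y|^2<\sigma-|\nabla u|^2\}}h(\Phi)(1-G)\dd y\dd v_g .
\end{multline}
In polar coordinates, and by Tonelli's theorem, the right-hand side is
$$
\frac12\int_0^\sigma\int_{\{|\nabla u|^2<s\}}(s-|\nabla u|^2)^{1/4}\,q_x\big(\sqrt{s-|\nabla u|^2}\big)\dd v_g\dd s .
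$$
The derivative of the left-hand side of \eqref{defect} is $\pi^2\delta(\sigma)$, where
$$
\delta(\sigma)=\int_\Sigma h(\nabla u)(\sigma-|\nabla u|^2)_+\dd v_g-\int_{B^n}h^{1-n}(\sigma-|z|^2)_+\dd z
$$
is locally Lipschitz on $(0,1)$. Therefore, for almost every $\sigma$,
$$
2\pi^2\sigma^{-1/4}\delta(\sigma)=\int_{\{|\nabla u|^2<\sigma\}}\Big(1-\frac{|\nabla u|^2}{\sigma}\Big)^{1/4}q_x\big(\sqrt{\sigma-|\nabla u|^2}\big)\dd v_g .
$$
By \eqref{qx}, the right-hand side is nonnegative and nondecreasing in $\sigma$. As $\delta$ is continuous, $\sigma^{-1/4}\delta(\sigma)$ has these two properties on all of $(0,1)$.

Fix $\sigma_0\in(0,1)$. For almost every $\sigma\in(\sigma_0,1)$ we obtain
$$
\int_{\{|\nabla u|^2<\sigma\}}h(\nabla u)\dd v_g-\int_{\{|z|^2<\sigma\}}h^{1-n}\dd z=\delta'(\sigma)\ge\frac{\delta(\sigma)}{4\sigma}\ge\frac{\delta(\sigma_0)}4 .
$$
Letting $\sigma\uparrow1$ and taking the supremum over $\sigma_0$ gives
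\begin{equation}\label{key}
\int_{\{|\nabla u|<1\}}h(\nabla u)\dd v_g\ge J(\beta)+\frac14\sup_{(0,1)}\delta\ \ge\ J(\beta).
\end{equation}

\medskip
{\bf Step 4:} {\it conclusion.} The integrand in \eqref{P} equals $h(\nabla u)$ where $|\nabla u|<1$, and it is at least $\beta-1$ elsewhere. So \eqref{key} yields
\begin{equation}\label{final}
P\ge(n-1)\beta|\Sigma|+J(\beta)+(\beta-1)\,\big|\{|\nabla u|\ge1\}\big|+\frac14\sup_{(0,1)}\delta .
\end{equation}
By \eqref{beta} and Step 3, the last two terms are nonnegative. Lemma \ref{lem-profile} now gives $P\ge I_n(|\Sigma|)$, which is \eqref{main-ineq}. \hfill$\square$

\subsection{Rigidity}\label{sub-rigid}

A geodesic ball in a totally geodesic $\Hy^n$ gives equality in \eqref{main-ineq}, by the definition of $I_n$. Conversely, assume that equality holds. Since $I_n$ is strictly subadditive, $\Sigma$ is connected. We keep the notation of \S\ref{sub-proof}.

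\medskip
{\bf Step 1:} {\it $\Sigma$ is totally geodesic.} By \eqref{final} and Lemma \ref{lem-profile}, we have $\beta>1$, $|\nabla u|<1$ almost everywhere, and $\delta\equiv0$. The left-hand side of \eqref{defect} equals $\pi^2\int_0^\sigma\delta$, so it vanishes. Hence $G=1$ almost everywhere on $\mathcal U$. In view of \eqref{trace}, equality holds in the arithmetic--geometric mean inequality, and by continuity
\begin{equation}\label{umbilic}
t\nabla^2u-t\langle\II_0,y\rangle=\big(h(\nabla u)+\langle y,e\rangle\big)\,{\rm Id}\qquad\text{on }\mathcal U .
\end{equation}
Comparing the terms linear in $y$ and using \eqref{conformal}, we find that $\II=0$ at the interior points where $|\nabla u|<1$. These points are dense, so $\II\equiv0$. Thus $\Sigma$ is immersed in a totally geodesic copy of $\Hy^n$.

\medskip
{\bf Step 2:} {\it $\Sigma$ is a ball.} After an isometry, this copy of $\Hy^n$ is the vertical half-space $\R^n\cap\{t>0\}$. Equality still holds in \eqref{main-ineq}, so we may repeat the construction in this position. We obtain $\beta>1$ and $u$ with $|\nabla u|\le1$ and, by \eqref{umbilic},
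$$\nabla^2u=\kappa\,{\rm Id}\quad\text{on }\Sigma,\qquad\text{where }\kappa=h(\nabla u)/t>0 .$$
Then $\nabla\kappa=t^{-2}\big(t\kappa-h(\nabla u)\big)e=0$. So $\kappa$ is constant, and $\nabla u=\kappa(x-x_0)$ for some $x_0\in\R^n$.

On $\partial\Sigma$, the Neumann condition and $|\nabla u|\le1$ give $|\nabla u|=1$. The immersion therefore maps $\Sigma$ into the closed Euclidean ball $K$ of centre $x_0$ and radius $1/\kappa$, and maps $\partial\Sigma$ into $\partial K$. Being an open map on the interior of $\Sigma$, it sends interior points to interior points. It is thus a local diffeomorphism of compact connected manifolds with boundary, hence a covering. Since $K$ is simply connected, it is a diffeomorphism. A closed Euclidean ball contained in the upper half-space is a geodesic ball, and the proof of Theorem \ref{main} is complete. \hfill$\square$

\begin{remark}\label{rem-codim}
For $m\le2$, Lemma \ref{lem-convex} is not needed to prove \eqref{main-ineq}. If one takes $N=n+2$, the squares in \eqref{defect} become first powers, and a single differentiation together with $G\le1$ suffices. The lemma provides the sign of a second derivative, which accounts for two further codimensions. For $m\ge5$ this scheme would require the sign of a derivative of higher order. Convexity of the individual fibres does not provide it, as the example of a centred ball $C$ shows.
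\end{remark}

\section{Sharp Sobolev and eigenvalue inequalities on minimal submanifolds}\label{sec-sob}

In this section $\Sigma$ is a compact $n$-dimensional minimal submanifold of $\Hy^{n+m}$ with $m\le4$. By Theorem \ref{main}, each of its components has nonempty boundary. Let $f\not\equiv0$ be smooth on $\Sigma$ and zero on $\partial\Sigma$. Put
$$L=\max|f|,\qquad \mu(s)=|\{|f|>s\}|,\qquad r(s)={\sf V}^{-1}(\mu(s)).$$
Fix $o\in\Hy^n$. The \emph{hyperbolic rearrangement} of $f$ is
$$
f^\star(x)=\varphi(d_g(o,x)),\qquad \varphi(\varrho)=\inf\{s\ge0:\ r(s)\le\varrho\}.
$$
It is equimeasurable with $|f|$, so the two functions have the same $L^q$-norms. The next proposition follows from Theorem \ref{main} by the classical argument of Aubin \cite{Aubin} and Talenti \cite{Talenti}, used in the same way in \cite{BK}.

\begin{proposition}\label{PS}
The function $f^\star$ is Lipschitz, and for every $p>1$,
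\begin{equation}\label{PS-ineq}
\int_\Sigma|\nabla_gf|^p\dd v_g\ge\int_{\Hy^n}|\nabla_gf^\star|^p\dd v_g .
\end{equation}
If equality holds, then $\{|f|=s\}$ has area $I_n(\mu(s))$ for almost every $s\in(0,L)$.
\end{proposition}

\begin{proof}
By Sard's theorem, for almost every $s\in(0,L)$ the set $\{|f|\ge s\}$ is a compact minimal submanifold of volume $\mu(s)$ with smooth boundary $\Gamma_s=\{|f|=s\}$. Theorem \ref{main} and the coarea formula give, for almost every $s$,
\begin{equation}\label{levels}
|\Gamma_s|\ge I_n(\mu(s)),\qquad -I_n(\mu(s))\,r'(s)=-\mu'(s)\ge\int_{\Gamma_s}\frac1{|\nabla_gf|}.
\end{equation}
Hence $-r'\ge1/\Lambda$ almost everywhere, where $\Lambda=\max|\nabla_gf|$. Since $r$ is monotone, $r(s_1)-r(s_2)\ge(s_2-s_1)/\Lambda$ for $0<s_1<s_2<L$. It follows that $\varphi$ is $\Lambda$-Lipschitz and that $\varphi(r(s))=s$. As $\varphi$ maps null sets to null sets, $\varphi'(r(s))r'(s)=1$ for almost every $s$. The coarea formula in $\Hy^n$ therefore gives
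$$
\int_{\Hy^n}|\nabla_gf^\star|^p\dd v_g=\int_0^L(-r')^{1-p}I_n(\mu)\dd s=\int_0^LI_n(\mu)^p(-\mu')^{1-p}\dd s .
$$
On $\Sigma$, the coarea formula, H\"older's inequality and \eqref{levels} give
$$
\int_\Sigma|\nabla_gf|^p\dd v_g=\int_0^L\Big(\int_{\Gamma_s}|\nabla_gf|^{p-1}\Big)\dd s\ge\int_0^L|\Gamma_s|^p(-\mu')^{1-p}\dd s .
$$
Both assertions now follow from the first inequality in \eqref{levels}.
\end{proof}

\subsection{Poincar\'e--Sobolev inequality}

\begin{proof}[Proof of Theorem \ref{sobolev}]
Inequality \eqref{sob-ineq} holds with $\Hy^n$ in place of $\Sigma$, for all functions in $W^{1,p}(\Hy^n)$. This is due to Benguria, Frank and Loss \cite{BFL} when $(n,p)=(3,2)$, and to Nguyen \cite{Nguyen} when $n\ge4$ and $\frac{2n}{n-1}\le p<n$. We apply it to $f^\star$. Equimeasurability and \eqref{PS-ineq} then give \eqref{sob-ineq} on $\Sigma$.

For the optimality, suppose that \eqref{sob-ineq} holds on $\Sigma$ with a constant $c$ in place of $S_{n,p}^p$. Given $\psi\in\mathcal C_0^\infty(\R^n)$, test it with $\varepsilon^{1-n/p}\psi(x/\varepsilon)$ in normal coordinates at an interior point. As $\varepsilon\to0$ the $L^p$-term tends to zero, and we get $\|\nabla\psi\|_p^p\ge c\|\psi\|_{p^\star}^p$. Hence $c\le S_{n,p}^p$.
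\end{proof}

\subsection{Rayleigh--Faber--Krahn inequality}

\begin{proof}[Proof of Theorem \ref{RFK}]
Choose a component $\Sigma_0$ with $\lambda_1(\Sigma_0)=\lambda_1(\Sigma)$, and let $f$ be its positive first eigenfunction. Then $f^\star\in W_0^{1,2}(\Sigma_0^\star)$, where $\Sigma_0^\star$ is the ball about $o$ of volume $|\Sigma_0|$. Proposition \ref{PS} and domain monotonicity give
$$
\lambda_1(\Sigma)=\frac{\int_{\Sigma_0}|\nabla_gf|^2\dd v_g}{\int_{\Sigma_0}f^2\dd v_g}\ge\frac{\int_{\Hy^n}|\nabla_gf^\star|^2\dd v_g}{\int_{\Hy^n}(f^\star)^2\dd v_g}\ge\lambda_1(\Sigma_0^\star)\ge\lambda_1(\Sigma^\star).
$$

Assume that equality holds throughout. The first eigenvalue of a ball is strictly decreasing in its radius, so $\Sigma_0=\Sigma$. By Proposition \ref{PS}, $|\Gamma_s|=I_n(\mu(s))$ for almost every $s$. By Hopf's lemma, $\nabla_gf$ does not vanish on $\partial\Sigma$, so $|\Gamma_s|\to|\partial\Sigma|$ and $\mu(s)\to|\Sigma|$ as $s\downarrow0$. Thus $|\partial\Sigma|=I_n(|\Sigma|)$, and Theorem \ref{main} shows that $\Sigma$ is a totally geodesic ball. Conversely, such a ball is isometric to $\Sigma^\star$.
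\end{proof}

\begin{thebibliography}{99}

\bibitem{ADNR} M. Agnoletto, M. F. Da Silva, S. Nardulli, R. Resende, The generalized Cartan--Hadamard conjecture. Preprint, 2026, arXiv:2610.37817.

\bibitem{Allard} W. K. Allard, On the first variation of a varifold. \textit{Ann. of Math. (2)} 95 (1972), 417--491.

\bibitem{Almgren} F. Almgren, Optimal isoperimetric inequalities. \textit{Indiana Univ. Math. J.} 35 (1986), 451--547.

\bibitem{Aubin} T. Aubin, Probl\`emes isop\'erim\'etriques et espaces de Sobolev. \textit{J. Differential Geom.} 11 (1976), 573--598.

\bibitem{BK} Z. M. Balogh, A. Krist\'aly, Sharp isoperimetric and Sobolev inequalities in spaces with nonnegative Ricci curvature. \textit{Math. Ann.} 385 (2023), 1747--1773.

\bibitem{BFL} R. D. Benguria, R. L. Frank, M. Loss, The sharp constant in the Hardy--Sobolev--Maz'ya inequality in the three dimensional upper half-space. \textit{Math. Res. Lett.} 15 (2008), 613--622.

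\bibitem{BC} K. Bezdek, R. Connelly, Pushing disks apart: the Kneser--Poulsen conjecture in the plane. \textit{J. Reine Angew. Math.} 553 (2002), 221--236.

\bibitem{Brendle} S. Brendle, The isoperimetric inequality for a minimal submanifold in Euclidean space. \textit{J. Amer. Math. Soc.} 34 (2021), 595--603.

\bibitem{BE} S. Brendle, M. Eichmair, Proof of the Michael--Simon--Sobolev inequality using optimal transport. \textit{J. Reine Angew. Math.} 804 (2023), 1--10.

\bibitem{Cabre} X. Cabr\'e, Elliptic PDE's in probability and geometry: symmetry and regularity of solutions. \textit{Discrete Contin. Dyn. Syst.} 20 (2008), 425--457.

\bibitem{Carleman} T. Carleman, Zur Theorie der Minimalfl\"achen. \textit{Math. Z.} 9 (1921), 154--160.

\bibitem{CM} J. S. Case, D. Mengesha, The sharp $L^2$-Michael--Simon inequality. Preprint, 2026, arXiv:2610.12309.

\bibitem{CGW} S. Chen, M. Ghomi, P. Wang, The isoperimetric inequality and CMC hypersurfaces in Cartan--Hadamard manifolds. Preprint, 2026, arXiv:2609.20517.

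\bibitem{Choe} J. Choe, Isoperimetric inequalities of minimal submanifolds. In: \textit{Global theory of minimal surfaces}, Clay Math. Proc. 2, Amer. Math. Soc., 2005, 325--369.

\bibitem{CG1} J. Choe, R. Gulliver, The sharp isoperimetric inequality for minimal surfaces with radially connected boundary in hyperbolic space. \textit{Invent. Math.} 109 (1992), 495--503.

\bibitem{CG2} J. Choe, R. Gulliver, Isoperimetric inequalities on minimal submanifolds of space forms. \textit{Manuscripta Math.} 77 (1992), 169--189.

\bibitem{HS} D. Hoffman, J. Spruck, Sobolev and isoperimetric inequalities for Riemannian submanifolds. \textit{Comm. Pure Appl. Math.} 27 (1974), 715--727.

\bibitem{MS} J. H. Michael, L. M. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \textit{Comm. Pure Appl. Math.} 26 (1973), 361--379.

\bibitem{MinSeo} S.-H. Min, K. Seo, Optimal isoperimetric inequalities for complete proper minimal submanifolds in hyperbolic space. \textit{J. Reine Angew. Math.} 694 (2014), 203--214.

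\bibitem{Nguyen} V. H. Nguyen, The sharp Poincar\'e--Sobolev type inequalities in the hyperbolic spaces $\Hy^n$. \textit{J. Math. Anal. Appl.} 462 (2018), 1570--1584.

\bibitem{OpenAI} OpenAI, Sharp integral fillings in CAT(0) spaces. Preprint, September 2026, github.com/openai/math.

\bibitem{Schulze} F. Schulze, Optimal isoperimetric inequalities for surfaces in any codimension in Cartan--Hadamard manifolds. \textit{Geom. Funct. Anal.} 30 (2020), 255--288.

\bibitem{Talenti} G. Talenti, Best constant in Sobolev inequality. \textit{Ann. Mat. Pura Appl.} 110 (1976), 353--372.

\bibitem{Tsiamis} R. Tsiamis, The sharp isoperimetric inequality for varifolds in codimension two. Preprint, 2026, arXiv:2609.22447.

\bibitem{Villani} C. Villani, \textit{Topics in optimal transportation}. Graduate Studies in Mathematics 58, Amer. Math. Soc., 2003.

\bibitem{Yau} S.-T. Yau, Isoperimetric constants and the first eigenvalue of a compact Riemannian manifold. \textit{Ann. Sci. \'Ecole Norm. Sup. (4)} 8 (1975), 487--507.

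\end{thebibliography}
\end{document}
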